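\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title{Magnetic complex structures on the whole cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a compact real-analytic Riemannian manifold with a closed real-analytic $2$-form $\beta$. Hall and Kirwin showed that the magnetic flow at time $i$ defines a complex structure on a sufficiently thin tube in $T^*M$. We ask when the tube can be taken to be all of $T^*M$, and answer the question completely for surfaces. Either the curvature is constant and nonnegative and $\beta$ is parallel, or $\beta=0$ and $M$ is covered by one of Sz\H{o}ke's spheres of revolution. The case $\beta=0$ is the classification of closed surfaces with entire Grauert tube.

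In every dimension, we prove global existence for all invariant fields on normal homogeneous spaces of compact semisimple groups. We also show that global existence for any one field forces $(M,g)$ to have an entire Grauert tube, and that every such tube is an affine variety, as conjectured by Burns.
\end{abstract}

\section{Introduction}

A compact real-analytic Riemannian manifold $(M,g)$ determines a complex structure near the zero-section of $TM\cong T^*M$, in which the tangent bundle of each geodesic is a holomorphic curve. This is the adapted complex structure of Lempert--Sz\H{o}ke \cite{LS,Sz1} and Guillemin--Stenzel \cite{GS}. If it extends to all of $T^*M$, one says that $(M,g)$ has an \emph{entire Grauert tube}. Compact normal homogeneous spaces have entire tubes \cite{Sz2}, and further examples arise by symplectic reduction \cite{Ag1}. An entire tube forces nonnegative sectional curvature \cite{LS}.

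Even on $S^2$, only partial classifications appear to have been known. Sz\H{o}ke \cite{Sz1} showed that the metrics of revolution with entire tube form a two-parameter family, and Burns and Leung \cite{BL} showed that a Zoll sphere with entire tube is round. For general surfaces, Aguilar \cite{Ag2} gave a criterion consisting of infinitely many differential inequalities; see also the discussion in \cite{ABI}.

A related conjecture of Burns \cite{Bu} asserts that every entire tube is an affine variety. Aguilar and Burns \cite{AB} announced a proof, together with the identification of the tube over $S^2$ with a quadric, a result that they also credit to Totaro. A central step of their argument has not been accepted; see \cite{To,So}. The Zoll case is proved in \cite{BL}. Recently Song \cite{So} showed that $g$ extends meromorphically to the tube, and used its determinant to prove that the complement of a hypersurface is affine.

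Meanwhile, Hall and Kirwin described the adapted structure as the image of the vertical polarization under the geodesic flow at time $i$ \cite{HK1}, and then replaced that flow by a magnetic flow \cite{HK}. Their main theorem produces a complex structure on a tube of some radius $R>0$. They obtain $R=\infty$ in two examples, the constant fields on $\R^2$ and on the round $S^2$.

In the present paper, we find all closed surfaces and all fields for which $R=\infty$. For $\beta\ne0$, the two examples of \cite{HK} turn out to be the only ones, up to coverings. For $\beta=0$, Sz\H{o}ke's list turns out to be complete with no assumption of symmetry. The proof passes through an algebraic compactification of the tube, which we construct in every dimension and which also leads to Burns' conjecture. We do not classify the cases with $R=\infty$ in dimension three or more.

Several ingredients come from earlier work. The use of matrix functions with positive imaginary part is due to Lempert and Sz\H{o}ke. The determinant of the continued metric was brought into the problem in \cite{AB,So}. Our compactification follows the general plan of Mok \cite{Mok} and Demailly \cite{De}, and our study of its boundary uses the methods of Mumford \cite{Mu} and Ramanujam \cite{Ra}. The Euler top appears as an obstruction, on $\mathrm{SU}(2)$, in \cite{ABI}.

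\section{Main Results}

Throughout, $(M^n,g)$ is compact, connected and real analytic, and $\beta$ is a closed real-analytic $2$-form. As in \cite{HK}, we put $\omega=dx^j\wedge dp_j$ and $\omega^\beta=\omega-\pi^*\beta$, and let $\Phi_\sigma$ be the flow of $E=|p|^2/2$ with respect to $\omega^\beta$. With $V$ denoting the complexified vertical distribution, let
\[
P_z(\sigma)=(\Phi_\sigma)_*V_{\Phi_{-\sigma}(z)}\subset T^{\C}_zT^*M .
\]
We add a superscript when several fields are in use. We call $(M,g,\beta)$ \textbf{entire} if the following hold.
\begin{enumerate}
\item[(a)] For every $z\in T^*M$, the map $\sigma\mapsto P_z(\sigma)$ continues holomorphically to a disk about $0$ of radius greater than $1$, and $P_z(\sigma)$ is jointly continuous in $z$ and $\sigma$ for $|\sigma|\le1$.
\item[(b)] For every $z\in T^*M$, we have $P_z(i)\cap\overline{P_z(i)}=0$.
\end{enumerate}
This is what Point 1 of \cite[Thm.~2.1]{HK}, with the regularity in \cite[Thm.~3.4]{HK}, requires when $R=\infty$. (The other two points of that theorem involve an arbitrary complexification of $M$ or an arbitrary function on $M$, and the radius there depends on this choice.) For $\beta=0$, being entire means having an entire Grauert tube.

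In polar coordinates on $S^2$, define
\begin{equation}\label{ga}
g_a=dr^2+\frac{\sin^2r}{1+a\sin^2r}\,d\phi^2,\qquad a>-1 .
\end{equation}
Sz\H{o}ke's family consists of the multiples of $g_a$ with $a\geq0$.

\begin{theorem}\label{surf}
(Surfaces) If $\dim M=2$, then $(M,g,\beta)$ is entire if and only if one of the following holds.
\begin{enumerate}
\item The metric $g$ has constant nonnegative curvature and $\beta$ is parallel.
\item We have $\beta=0$, and the universal cover of $(M,g)$ is isometric to $(S^2,cg_a)$ for some $a,c>0$.
\end{enumerate}
\end{theorem}

The other two theorems hold in all dimensions.

\begin{theorem}\label{alg}
(Algebraicity) Suppose $(M,g,\beta)$ is entire. Then the following hold.
\begin{enumerate}
\item The triple $(M,g,0)$ is entire. Let $X$ denote $T^*M$ with the adapted complex structure.
\item We have $X=Y\setminus D$, where $Y$ is a smooth projective variety and $D$ is a divisor, both defined over $\R$, and conjugation is $(x,p)\mapsto(x,-p)$. The regular functions on $X$ are the holomorphic functions that are $O(e^{k|p|})$ for some $k$. The inverse metric $g^{-1}$ extends to a regular tensor on $X$.
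\item The manifold $X$ is biholomorphic to an affine variety.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{exist}
(Global existence) Suppose $(\hat M,\hat g)$ has an entire Grauert tube. Let a compact group $H$ act on $\hat M$ freely by isometries, with Riemannian quotient $(M,g)$. Let $\alpha$ be the $1$-form dual to a Killing field of constant length on $\hat M$, and suppose $d\alpha$ is the pullback of a form $\beta$ on $M$. Then $(M,g,\beta)$ is entire, and the magnetic complex structure is K\"ahler for $\omega^\beta$ on all of $T^*M$.
\end{theorem}

\begin{corollary}\label{homog}
Let $G$ be a compact connected semisimple Lie group with a bi-invariant metric, and let $H$ be a closed subgroup. Then $G/H$ is entire for every $G$-invariant closed $2$-form $\beta$.
\end{corollary}

The three points of Theorem \ref{alg} are proved in Sections \ref{sec:pos} and \ref{sec:alg}, and Theorem \ref{exist} in Section \ref{sec:exist}. Sections \ref{sec:S2} and \ref{sec:mag} complete the proof of Theorem \ref{surf}; they do not use Point 3 of Theorem \ref{alg}. The letters $C$, $c$ and $\nu$ denote positive constants that may change from line to line.

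\section{Positivity and growth of the flow}\label{sec:pos}

A complex Lagrangian subspace is \emph{positive} if $-i\omega^\beta(v,\bar v)>0$ for its nonzero vectors. In a real symplectic basis, the positive subspaces are the graphs $\{(Zv,v)\}$ with $Z$ symmetric and $\im Z>0$. The Cayley transform $(Z-i)(Z+i)^{-1}$ identifies them with the symmetric matrices of norm less than $1$, and it identifies the semipositive subspaces with those of norm at most $1$.

A positive subspace determines a K\"ahler inner product, whose Gram matrix on the first $n$ basis vectors is $(\im Z)^{-1}$. We write $|\cdot|_{z,\sigma}$ for the norm determined by $P_z(\sigma)$. Suppose $P_z$ is holomorphic and positive on a domain with Poincar\'e distance $d$ (of curvature $-1$). Every nonzero real vector $a$ is the first vector of a symplectic basis, so Harnack's inequality for $\im Z$ gives
\begin{equation}\label{harnack}
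|a|^2_{z,\sigma}\le e^{d(\sigma,\sigma')}\,|a|^2_{z,\sigma'} .
\end{equation}

Let $N_\lambda$ denote scaling in the fibers. For real $s$ and $\lambda>0$, the equations of motion give
\begin{align}
P_z(s+\sigma)&=(\Phi_s)_*P_{\Phi_{-s}(z)}(\sigma),\label{flow}\\
(N_\lambda)_*P^{\beta}_z(\lambda\sigma)&=P^{\lambda\beta}_{N_\lambda z}(\sigma).\label{scale}
\end{align}
Near $\sigma=0$, the subspace $P_z^{\epsilon\beta}(\sigma)$ is analytic in $(z,\epsilon,\sigma)$. In a basis whose last $n$ vectors are vertical, its matrix is $Z(\sigma)=\sigma g^{-1}+O(\sigma^2)$, which is real for real $\sigma$. Hence $P^{\epsilon\beta}_z(i\tau)$ is positive for all small $\tau>0$, uniformly for $(z,\epsilon)$ in a compact set.

\begin{lemma}\label{strip}
If $(M,g,\beta)$ is entire and $\epsilon>0$, then each $P_z^{\epsilon\beta}$ is holomorphic near the strip $|\im\sigma|\le1/\epsilon$ and positive for $0<\im\sigma\le1/\epsilon$.
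\end{lemma}

\begin{proof}
By (\ref{scale}) we may take $\epsilon=1$, and (\ref{flow}) gives the continuation to the strip. Consider the set of $r\ge0$ such that $P_z(i\tau)$ is positive whenever $|p|\le r$ and $0<\tau\le1$. It contains $0$, by the computation on the zero-section in \cite[Thm.~3.9]{HK}. It is open, by compactness and the uniform positivity for small $\tau$.

If it contains $[0,r)$ and $|p|=r$, then $P_z$ is semipositive for $0<\im\sigma\le1$, by continuity and (\ref{flow}). The maximum principle for the Cayley transform shows that $P_z$ is positive for $0<\im\sigma<1$. A null vector in $P_z(i)$ would lie in $\overline{P_z(i)}$, which (b) excludes. So the set is also closed, and (\ref{flow}) finishes the proof.
\end{proof}

Let $\HH$ be the upper half-plane. The next lemma contains Point 1 of Theorem \ref{alg}.

\begin{lemma}\label{zero}
If $(M,g,\beta)$ is entire, then $P^0_z(\sigma)$ continues to all $\sigma\in\C$, is jointly real analytic, and is positive on $\HH$.
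\end{lemma}

\begin{proof}
Fix $z$, and choose symplectic bases for $\omega^{\epsilon\beta}$ depending continuously on $\epsilon$. The Cayley transforms of $P_z^{\epsilon\beta}$ are bounded by $1$ on strips that exhaust $\HH$, and they converge near $\sigma=0$ as $\epsilon\to0$. By Vitali's theorem and the maximum principle, $P^0_z$ continues to a positive family on $\HH$. Reflection and (\ref{flow}) extend it to $\C$.

Joint analyticity is clear near real $\sigma$. To prove it on $\HH$, use a real-analytic symplectic frame near a point $z_0$. The Cayley transform of $P^0_z(\sigma)$ is holomorphic for complex $z$ near $z_0$ and $|\sigma|<2\delta$, for some $\delta>0$. Expand it as $\sum Z_k(z)\zeta^k$, with $\zeta=(\sigma-i\delta)/(\sigma+i\delta)$. Then $\|Z_k\|\le C^{k+1}$ on a complex neighborhood of $z_0$, and $\|Z_k\|\le1$ at real points. By the two-constants theorem, for each $\lambda>1$ we have $\|Z_k\|\le C\lambda^k$ on a smaller complex neighborhood. The series is therefore jointly holomorphic there for $|\zeta|<1/\lambda$.
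\end{proof}

\begin{lemma}\label{poly}
Suppose $(M,g,\beta)$ is entire, and fix any metric on $T^*M$. For $|p|=1$, $0\le\epsilon\le1$ and real $t$ with $\epsilon|t|\le1$, the differential of $\Phi_t^{\epsilon\beta}$ has norm at most $C(1+|t|)^\nu$, with $C$ and $\nu$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
For a small fixed $\tau_0$, the norms $|\cdot|_{z,i\tau_0}$ are equivalent to the given one, uniformly in $\epsilon$. By (\ref{flow}), $|(\Phi_t)_*a|_{\Phi_t(z),i\tau_0}=|a|_{z,i\tau_0-t}$. In the strip $0<\im\sigma<1/\epsilon$, join $i\tau_0$ to $i\tau_0-t$ by moving up to height $\max(\tau_0,|t|/2)$, across, and down. This path has Poincar\'e length at most $C\log(2+|t|)$. Now apply (\ref{harnack}).
\end{proof}

\section{Global existence}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $U$ be the Killing field. Translation by $\alpha$ in the fibers preserves $V$ and carries the magnetic system $(\hat M,\hat g,d\alpha)$ to the system with the canonical form and the Hamiltonian
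\[
\tfrac12|p-\alpha|^2=E-p(U)+\mathrm{const}.
\]
The flow of $p(U)$ commutes with the geodesic flow and preserves $V$. So the subspaces $\hat P_z(\sigma)$ of the magnetic system are translates of those of the geodesic flow. By Lemma \ref{zero}, they are defined for all $\sigma\in\C$, real analytic, and positive on $\HH$.

The covectors that annihilate the $H$-orbits form a coisotropic submanifold, invariant under the magnetic flow. Its quotient by $H$ is $(T^*M,\omega^\beta)$, with the magnetic flow of $(g,\beta)$. Let $W$ be the complexified tangent space of this submanifold at $z$, so that its symplectic orthogonal $W^\perp$ is tangent to the $H$-orbit. For real $\sigma$, the subspace $P(\sigma)$ of the quotient is the image of $\hat P_z(\sigma)\cap W$ in $W/W^\perp$.

Now $\hat P_z(\sigma)\cap W^\perp=0$ for every $\sigma\in\C$. For real $\sigma$ this holds because $H$ acts freely on $\hat M$. For nonreal $\sigma$ it holds because the Hermitian form is definite on $\hat P_z(\sigma)$ and zero on $W^\perp$. Hence $\hat P_z(\sigma)\cap W$ has constant dimension, and its image is the required continuation. It is real analytic and positive on $\HH$, and it is integrable by \cite[Thm.~3.8]{HK}.
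\end{proof}

\begin{proof}[Proof of Corollary \ref{homog}]
The group $G$ has an entire tube \cite{Sz2}. By Whitehead's lemma, the pullback of $\beta$ to $G$ is $d\alpha$ with $\alpha$ left invariant. The dual vector field is a Killing field of constant length.
\end{proof}

We can now verify that the cases listed in Theorem \ref{surf} are entire. The property is unaffected by finite coverings, and by (\ref{scale}) a constant rescaling of $g$ amounts to a rescaling of $\beta$. For a parallel field on a flat torus, the linearized flow is the same at all points, so the computation on the zero-section in \cite[Thms.~3.1 and 3.9]{HK} applies everywhere. Constant fields on the round sphere are covered by Corollary \ref{homog}. Finally, $g_a$ with $a>0$ is the quotient of the product of $S^2$ and a circle of radius $a^{-1/2}$ by the diagonal circle action, so Theorem \ref{exist} applies with $\alpha=0$.

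\section{Holomorphic functions}\label{sec:fun}

In Sections \ref{sec:fun}--\ref{sec:S2}, we assume that $\beta=0$ and that $(M,g,0)$ is entire. We give $X=T^*M$ the K\"ahler structure defined by $P(i)$, write $dV=\omega^n$, and put $u=|p|$. The following facts are known near the zero-section \cite{LS,GS,HK1}, and they extend to $X$ by analyticity.
\begin{enumerate}
\item The form $\omega$ is a constant multiple of $\ddb u^2$. The function $u$ is plurisubharmonic, and $(\ddb u)^n=0$ off $M$.
\item For each $z$, the map $\gamma_z(s+i\tau)=N_\tau\Phi_s(z)$ from $\C$ to $X$ is holomorphic.
\item The map $\iota=N_{-1}$ is antiholomorphic.
\end{enumerate}
In particular, $\varphi=\sqrt{1+u^2}$ is a smooth strictly plurisubharmonic exhaustion, and $|du|$ is bounded. Integrating by parts against a cutoff function of $u^2/r^2$, we find that every smooth plurisubharmonic $v\ge0$ satisfies
\begin{equation}\label{cutoff}
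\int_{u<r}\ddb v\wedge\omega^{n-1}\le C\int_{u<2r}v\,dV,\qquad r\ge1 .
\end{equation}
From (\ref{flow}) and (\ref{scale}), we also have
\begin{equation}\label{length}
|(N_\tau\Phi_s)_*a|^2=\tau\,|a|^2_{z,-s+i\tau},\qquad a\in T_zX,\ \tau>0 .
\end{equation}

\begin{lemma}\label{Gamma}
The inverse metric extends to a holomorphic section $\Gamma$ of $S^2T^{1,0}X$ whose norm is bounded.
\end{lemma}

\begin{proof}
A $(1,0)$-covector at $z$ has the form $\alpha=\omega(a,\cdot)$ with $a\in P_z(-i)$. Extend $a$ to a holomorphic family $a(\sigma)\in P_z(\sigma)$ near $\sigma=-i$, and set $\Gamma(\alpha,\alpha)=\omega(a'(-i),a)$. Since $P_z(-i)$ is Lagrangian, this does not depend on the extension, and it defines a real-analytic tensor. In a basis with $Z(i)=i\mathbf 1$, its matrix is $Z'(-i)=\overline{Z'(i)}$, which is bounded by the Schwarz lemma.

Let $f$ be real analytic on $M$, and let $a(\sigma)$ be the Hamiltonian vector of $f\circ\pi\circ\Phi_{-\sigma}$ at $z$. For real $\sigma$, we have $a(\sigma)\in P_z(\sigma)$ and
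\[
\omega(a'(\sigma),a(\sigma))=g^{-1}(df,df)(\pi\circ\Phi_{-\sigma}(z)).
\]
For $z$ near $M$, continue this identity to $\sigma=-i$. By Point 3 of \cite[Thm.~2.1]{HK}, it says that $\Gamma(df_\C,df_\C)$ is the holomorphic extension of $g^{-1}(df,df)$, where $f_\C$ is the holomorphic extension of $f$. So $\Gamma$ extends $g^{-1}$ and is holomorphic near $M$, and hence everywhere.
\end{proof}

Thus $\Delta=\det\Gamma$ is a nonzero bounded holomorphic section of $K_X^{-2}$. Let $\cA_k$ be the space of holomorphic functions that are $O(e^{ku})$. Let $\cA=\bigcup\cA_k$, and let $\cK$ be the field of fractions of $\cA$. Both carry the conjugation $F\mapsto\overline{F\circ\iota}$.

\begin{lemma}\label{A}
The following hold.
\begin{enumerate}
\item If $F$ is holomorphic and $|F|e^{-ku}$ is bounded or integrable, with $k\ge0$, then $|F|\le e^{ku}\max_M|F|$.
\item We have $\dim\cA_k\le C(1+k)^n$.
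\item If $F_1,F_2\in\cA$, then $\Gamma(dF_1,dF_2)\in\cA$.
\item Let $\xi$ be a holomorphic section of $K_X^{-m}$, $m\ge0$. If $|b\xi|=O(e^{ku})$ for some nonzero $b\in\cA$, then $|\xi|=O(e^{k'u})$ for some $k'$. In particular, $\cK\cap\mathcal O(X)=\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The volume form is a constant multiple of $\tau^{n-1}d\tau\,d\mu$, where $\tau=u$ and $\mu$ is the flow-invariant measure on $\{u=1\}$. By Fubini's theorem, for almost every unit $z$, the function
\[
|F(\gamma_z(s+i\tau))|\,e^{-k\tau}(1+s^2+\tau^2)^{-2}
\]
is integrable on $\HH$. By the mean value inequality, $F(\gamma_z(\sigma))e^{ik\sigma}$ grows at most polynomially on $\HH$. On the real axis it is bounded by $\max_M|F|$. The Phragm\'en--Lindel\"of theorem gives the estimate on almost every $\gamma_z$, and continuity gives it everywhere.

(2) Cover $M$ by finitely many coordinate balls in $X$ whose doubles lie in $\{u<1\}$. If $F\in\cA_k$ vanishes to order $j$ at their centers, then $\max_M|F|\le2^{-j}e^k\max_M|F|$, by the Schwarz lemma and Point 1. So $F=0$ once $j>2k$, and the vanishing imposes $O(j^n)$ conditions.

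(3) By (\ref{cutoff}) with $v=|F_j|^2$, the functions $|dF_j|^2e^{-ku}$ are integrable for large $k$. Apply Lemma \ref{Gamma} and Point 1.

(4) We may assume that $k\ge1$ and $b\in\cA_k$. The unit covectors $z$ with $b\circ\gamma_z\not\equiv0$ are dense; fix one, and a symplectic basis at $z$ with $Z(i)=i\mathbf 1$. Differentiating $z\mapsto\gamma_z(\sigma)$ along the first $n$ basis vectors gives a holomorphic frame of $\gamma_z^*T^{1,0}X$ over $\HH$. By (\ref{length}) and (\ref{harnack}), its Gram matrix and the inverse of that matrix are bounded by $C|\sigma|^\nu$ for $\im\sigma\ge1$, uniformly in $z$. Let $\tilde\xi(\sigma)$ be the coefficient of $\xi$ in this frame. On the line $\im\sigma=1$ we have $u=1$, so $|\tilde\xi|\le C|\sigma|^\nu$ there, uniformly in $z$.

The function $b\circ\gamma_z$ is entire of exponential type at most $k$. By the minimum modulus theorem \cite[Ch.~I]{Le}, there are circles $|\sigma-i|=r_j\to\infty$ on which $\log|b\circ\gamma_z|\ge-C_0kr_j$, where $C_0$ is an absolute constant. So $\log|\tilde\xi|\le(C_0+2)kr_j$ on their upper halves, for large $j$. The Phragm\'en--Lindel\"of theorem, applied to $\tilde\xi/\sigma^\nu$, now gives
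\[
|\tilde\xi(\sigma)|\le C|\sigma|^\nu e^{2(C_0+2)k\im\sigma},\qquad \im\sigma\geq1,
\]
with $C$ independent of $z$. Put $\sigma=i\tau$ and use the density of the chosen $z$.
\end{proof}

Let $\cH_k$ be the space of holomorphic $n$-forms $\Omega$ with $\int|\Omega|^2e^{-ku}\,dV<\infty$. For $\Omega,\Omega'\in\cH_k$, Lemma \ref{A} gives $\Omega\Omega'\Delta\in\cA_k$. Consequently $\cH_k$ is finite dimensional, and $\Omega/\Omega'\in\cK$ when $\Omega'\neq0$.

Given finitely many points of $X$, choose local coordinates $t_j$ centered at them and cutoff functions $\chi_j$. For small $\delta>0$, the function $\varphi+\delta\sum\chi_j\log|t_j|^2$ is strictly plurisubharmonic. H\"ormander's $L^2$ estimate for $n$-forms needs no curvature hypothesis. Applying it with $k$ times this weight shows that
\begin{equation}\label{jets}
\cH_k\text{ realizes all jets of order at most }\delta k-n\text{ at the given points.}
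\end{equation}
Hence elements of $\cK$ give local coordinates at each point of $X$, and any two points are separated by an element of $\cK$ that is holomorphic at both.

Choose $f_1,\dots,f_n\in\cA$, real on $M$, with $df:=df_1\wedge\dots\wedge df_n\not\equiv0$. If $\cA$ contains $d$ elements that are linearly independent over $\C(f_1,\dots,f_n)$, then counting monomials gives $\liminf k^{-n}\dim\cA_k\ge cd$, with $c$ independent of $d$. By Point 2 of Lemma \ref{A}, $\cK$ is therefore a finite extension of $\C(f_1,\dots,f_n)$. By Point 3, the nonzero function
\[
h_0=\det\big(\Gamma(df_j,df_l)\big)=(df)^2\Delta
\]
belongs to $\cA$.

\section{Algebraicity}\label{sec:alg}

We first bound $u$ from above in terms of functions in $\cA$. We use the following case of Ohsawa's extension theorem \cite{Oh}. Let $\psi$ be plurisubharmonic on a Stein $n$-fold, and let $s=(s_1,\dots,s_n)$ be holomorphic, with $s(z)=0$ and $ds(z)\ne0$, where $ds=ds_1\wedge\dots\wedge ds_n$. Then there is a holomorphic $n$-form $\Omega$ with $\Omega(z)=ds(z)$ and
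\[
\int e^{-\psi}(1+|s|^2)^{-n-1}\,i^{n^2}\Omega\wedge\bar\Omega\le C_n\,e^{-\psi(z)} .
\]

\begin{lemma}\label{upper}
There is a finite tuple $F$ of elements of $\cA$ such that
\begin{equation}\label{ubound}
|h_0|\,e^u\le C(1+|F|)^\nu .
\end{equation}
\end{lemma}

\begin{proof}
For $z$ with $df(z)\ne0$, apply Ohsawa's theorem with $s=f-f(z)$ and $\psi=u$. We have $1+|s|^2\le2(1+|f(z)|^2)(1+|f|^2)$, and $f_j\in\cA$. So for some $k$ independent of $z$,
\[
\int|\Omega^2\Delta|\,e^{-ku}\,dV\le C(1+|f(z)|^2)^{n+1}e^{-u(z)} .
\]
The left side is a norm on the finite-dimensional space $\Delta\cdot\operatorname{span}(\cH_k\cdot\cH_k)\subset\cA_k$. So the coefficients of $\Omega^2\Delta$ in a fixed basis obey the same bound. Evaluate at $z$, where $\Omega^2\Delta=h_0$, and let $F$ consist of that basis and the $f_j$.
\end{proof}

Fix a nonzero form $\Omega_0$ in some $\cH_k$. Enlarge $F$ so that it generates $\cK$ and includes $h_0$ and $\Omega_0^2\Delta$. The Zariski closure $\mathcal V$ of $F(X)$ is an irreducible affine $n$-fold. Choose a nonzero multiple $h\in\C[F]$ of $h_0\Omega_0^2\Delta$ such that $\mathcal V_h=\{h\ne0\}\subset\mathcal V$ is smooth, and put $X_h=\{h\neq0\}\subset X$.

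The map $F:X_h\to\mathcal V_h$ is a local biholomorphism, because $df\ne0$ on $X_h$. It is injective, because $\cK$ separates points, and it is proper, by (\ref{ubound}). So it is a biholomorphism. (That the complement of a hypersurface is affine is Song's theorem \cite{So}.) Each $\Omega\in\cH_k$ is a rational form on $\mathcal V_h$, since the holomorphic function $\Omega/df$ has the rational square $\Omega^2\Delta/h_0$.

\medskip
\begin{proof}[Proof of Theorem \ref{alg}, Point 2]
Let $S_k$ be the set of points at which $\cH_k$ fails to generate $1$-jets. These analytic sets decrease with $k$, and their intersection is empty by (\ref{jets}). Take $k$ so large that $\cH_k$ contains $\Omega_0$ and all the $F_j\Omega_0$. Then $S_k$ is disjoint from $X_h$.

The linear system $\cH_k$ is invariant under conjugation, and it immerses $X\setminus S_k$ in a projective space. Normalize the Zariski closure of the image, and resolve the singularities over $\R$ without changing the smooth locus. This gives a smooth projective variety $Y$ with function field $\cK$. The immersion lifts to a local biholomorphism $X\setminus S_k\to Y$, since normalization separates local branches. The lift is injective because $\cK$ separates points. Its image $\mathcal U$ contains a nonempty Zariski open set, because $X_h\cong\mathcal V_h$.

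Let $D$ be the union of the prime divisors of $Y$ that do not meet $\mathcal U$. Every other prime divisor meets $\mathcal U$ in a nonempty open subset, so by Hartogs' theorem holomorphic functions on $\mathcal U$ extend to $Y\setminus D$. As $X$ is Stein, the inverse of the lift extends to a holomorphic map $\rho:Y\setminus D\to X$. Its Jacobian has no zeros. Indeed, the zero set would be a union of algebraic divisors that miss $\mathcal U$.

By continuity, $\mathcal U=\rho^{-1}(X\setminus S_k)$. So $\mathcal U$ is the set where the forms $\rho^*\Omega$, $\Omega\in\cH_k$, generate $1$-jets. These forms are rational and holomorphic on $Y\setminus D$, so $\mathcal U$ is Zariski open. In particular, $X\setminus S_k$ has finite Betti numbers.

Suppose $S_k$ is nonempty, of codimension $j$. In the exact sequence
\[
H^{2j-1}(X\setminus S_k;\Q)\to H^{2j}(X,X\setminus S_k;\Q)\to H^{2j}(X;\Q),
\]
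the outer terms are finite dimensional. The middle term is a product of copies of $\Q$, one for each component of $S_k$ of codimension $j$. So there are finitely many such components, and by (\ref{jets}) we can lower $\dim S_k$ by increasing $k$. After finitely many steps $S_k$ is empty, and then $X\cong Y\setminus D$. The statements about functions and about $\Gamma$ follow from Points 4 and 3 of Lemma \ref{A}.
\end{proof}

For Point 3 we quote two results. The first is due to Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa \cite[Sec.~6, Thm.~6.2 and Prop.~6.6]{ELMNP}. For a point $z$ of a smooth projective variety, the moving Seshadri constant $\varepsilon(\|L\|;z)$ is a continuous function of the real numerical class $L$, homogeneous of degree one. It is positive exactly when $z$ is outside the augmented base locus of $L$. It is at least $j$ if $L$ is a big line bundle whose sections generate $j$-jets at $z$.

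The second is Demailly's criterion \cite[Sec.~9]{De}, restated in \cite[Thm.~1.1]{So}. Let $X$ be a connected Stein $n$-fold with finite-dimensional real cohomology and a smooth strictly plurisubharmonic exhaustion $\varphi$. Suppose that $\int_X(\ddb\varphi)^n<\infty$, and that
\[
\operatorname{Ric}(\ddb e^\varphi)+\ddb\psi\ge0
\]
for some continuous $\psi\le C\varphi+C$. Then $X$ is biholomorphic to an affine variety.

\medskip
\begin{proof}[Proof of Theorem \ref{alg}, Point 3]
By (\ref{ubound}), there is an integer $\ell>0$ such that $e^u\le C|s|^{-2\ell}$ near a general point of each component of $D$, where $s$ is a local equation of $D$. With $L=\mathcal O_Y(\ell D)$, it follows that $\cH_k\subset H^0(Y,K_Y+kL)$.

Fix $z\in X$. By (\ref{jets}), for large $k$ the bundle $K_Y+kL$ is big and
\[
\varepsilon(\|L+K_Y/k\|;z)\ge\delta-(n+1)/k .
\]
Letting $k\to\infty$ gives $\varepsilon(\|L\|;z)>0$. So the augmented base locus of $L$ lies in $D$. This means that for an ample $L'$ and some $m$, the stable base locus of $mL-L'$ lies in $D$. For large and divisible $j$, the bundle
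\[
jmL-K_Y=j(mL-L')+(jL'-K_Y)
\]
is then generated by its sections at every point of $X$. Since $L$ is trivial on $X$, we obtain regular sections $\xi_1,\dots,\xi_q$ of $K_X^{-1}$ with no common zero.

Each $\xi_j^2/\Delta$ lies in $\cK$, and $\Delta$ is bounded. Point 4 of Lemma \ref{A} therefore gives $|\xi_j|=O(e^{ku})$ for some $k$. Take $\varphi=\sqrt{1+u^2}$ and $\psi=\log\sum|\xi_j|^2$, with the norms in $\psi$ computed for $\ddb e^\varphi$. The Ricci inequality holds because the $\xi_j$ are holomorphic, and $\psi\le C\varphi+C$ because $\ddb e^\varphi\le Ce^u\omega$. Finally, Stokes' theorem gives
\[
\int_{u<r}(dd^c\varphi)^n=\Big(\frac{r}{\sqrt{1+r^2}}\Big)^{n}\int_{u=r}d^cu\wedge(dd^cu)^{n-1},
\]
and the last integral is independent of $r$ by the Monge--Amp\`ere equation. So Demailly's criterion applies.
\end{proof}

\section{The $S^2$ case}\label{sec:S2}

\begin{theorem}\label{sphere}
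A metric on $S^2$ with entire Grauert tube is isometric to $cg_a$ for some $c>0$ and $a\ge0$.
\end{theorem}

We first identify $X$, and then show that $\Gamma$ has the smallest possible growth at infinity.

\begin{lemma}\label{quadric}
As a real algebraic variety, $X$ is the quadric $x_1^2+x_2^2+x_3^2=1$.
\end{lemma}

\begin{proof}
After blowing up over $\R$, we may assume that $D$ has simple normal crossings. It has no real points, because $Y(\R)$ is the closure of $Y(\R)\cap X=M$, which is compact. Since $X$ is diffeomorphic to $T^*S^2$, the divisor $D$ is connected, and the boundary of a regular neighborhood of $D$ has fundamental group $\mathbb Z/2$. It follows \cite{Mu} that $D$ is a tree of rational curves with $|d(D)|=2$, where $d$ denotes the determinant of minus the intersection matrix.

Conjugation cannot reverse an edge of the tree, since that would give a real point. So it preserves a component $\Sigma$, and acts freely on it. The branches of the tree at $\Sigma$ therefore come in conjugate pairs $B_j,\bar B_j$. Moreover $\Sigma^2$ is even, since the normal bundle of $\Sigma$ has a real meromorphic section.

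Let $B_j'$ be $B_j$ with the component meeting $\Sigma$ removed, and let $b=\prod_jd(B_j)$. Expanding the determinant at $\Sigma$ gives
\[
d(D)=b\Big(-\Sigma^2\,b-2\sum_jd(B_j')\prod_{l\ne j}d(B_l)\Big).
\]
The second factor is even, so $d(B_j)=\pm1$ for all $j$. The branches $B_j$ and $\bar B_j$ are disjoint and have the same intersection matrix, so by the Hodge index theorem this matrix is negative definite. Thus $B_j$ contracts to a normal point, whose local fundamental group $\Pi_j$ is perfect.

Mumford's presentation \cite{Mu} of the fundamental group at infinity has one generator for each component of $D$. Kill the generators belonging to $\Sigma$ and to all branches except $B_j$ and $\bar B_j$. The quotient is $(\Pi_j*\bar\Pi_j)/(m\bar m)$, where $m$ and $\bar m$ are the generators for the components meeting $\Sigma$. These have the same order, so the quotient is an amalgamated product and contains $\Pi_j$. But it is a quotient of $\mathbb Z/2$, so $\Pi_j$ is trivial. By Mumford's theorem, $B_j$ contracts to a smooth point.

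Blow down all the branches. Now $Y$ is a smooth real projective surface and $D=\Sigma$ is irreducible, with $|\Sigma^2|=2$. The surface $Y$ is simply connected, and $H_2(Y;\Q)$ has the orthogonal basis $\Sigma,M$. As $M$ is totally real, $M^2=-2$ and $K_Y\cdot M=0$. Hence $\Sigma^2=2$ and $p_g=0$. Noether's formula gives $K_Y^2=8$, so $K_Y\equiv\pm2\Sigma$. The curve $\Sigma$ is ample by Nakai's criterion, since $X$ contains no compact curves.

If $\Theta\in H^0(Y,2K_Y)$, then the holomorphic function $\Theta\Delta$ is integrable on $X$. By Point 1 of Lemma \ref{A} with $k=0$ it is constant, and hence zero. So $H^0(Y,2K_Y)=0$, and by Riemann--Roch $K_Y$ is not ample. Therefore $K_Y\equiv-2\Sigma$, which forces $Y\cong\mathbb P^1\times\mathbb P^1$, with $\Sigma$ of bidegree $(1,1)$. The system $|\Sigma|$ embeds $Y$ as a real quadric in $\mathbb P^3$, with real points but none at infinity. So $X$ is an ellipsoid.
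\end{proof}

\begin{lemma}\label{degree}
The polynomials $\Gamma(dx_j,dx_l)$ have degree at most $2$ on the quadric.
\end{lemma}

\begin{proof}
Write $|x|^2=\sum|x_j|^2$, and put
\[
v=\log(1+|x|^2),\qquad \eta^2=\frac{\sum|dx_j|^2}{1+|x|^2},
\]
where $|dx_j|$ is computed in the K\"ahler metric. Then $\eta^2$ is a constant multiple of the trace of $\ddb v+i\partial v\wedge\bar\partial v$, and this form is at most $\ddb(1+v)^2$. Since $x_j\in\cA$, we have $v\le C(1+u)$. So (\ref{cutoff}) gives
\begin{equation}\label{energy}
\int_{u<r}\eta^2\,dV\le Cr^4,\qquad r\ge1 .
\end{equation}

Suppose that some $Q=\Gamma(dx_j,dx_l)$ has degree at least $3$. The leading forms of $Q$ and $h_0$ vanish on a finite subset of the conic $\Sigma$ at infinity, and $\iota$ acts freely on this subset. Choose a smooth function $\chi$ on $Y$ with $\chi\circ\iota=-\chi$ that takes only the values $\pm1$ on a neighborhood $\mathcal N$ of the subset.

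Outside $\mathcal N$, for $|x|$ large, we have $|Q|\ge c|x|^3$ and $|h_0|\ge c$. The first inequality and the boundedness of $\Gamma$ give $\eta^2\ge c|x|$. The second and (\ref{ubound}) give $e^u\le C|x|^\nu$. So for some $\delta>0$, we have $\eta\ge ce^{\delta u}$ outside $\mathcal N$ when $u$ is large. Let $T_r=\{r\le u\le2r\}$. By (\ref{energy}), for large $r$,
\begin{equation}\label{small}
\int_{T_r\setminus\mathcal N}(1+\eta)\,dV\le Cr^4e^{-\delta r}.
\end{equation}

By (\ref{length}) and (\ref{harnack}), the map $N_r:T_1\to T_r$ is $r$-Lipschitz, and it multiplies $dV$ by a constant. The function $\chi$ has mean zero on $T_r$, because $\iota$ preserves volume. The Poincar\'e inequality on the connected manifold $T_1$ therefore gives
\[
\int_{T_r}|\chi|\,dV\le Cr\int_{T_r}|d\chi|\,dV .
\]
Now $d\chi=0$ on $\mathcal N$, and $|d\chi|\le C\eta$ everywhere, since $\ddb v$ is the Fubini--Study form. By (\ref{small}), the right side tends to $0$. But $|\chi|=1$ on $\mathcal N$, so by (\ref{small}) again the left side tends to infinity. This is a contradiction.
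\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
On the unit sphere, the matrix $\Gamma(dx_j,dx_l)$ is real and symmetric and annihilates $x$. By Lemma \ref{degree}, we may write it as $\Gamma_1(x)+\Gamma_2(x)$, with $\Gamma_d$ homogeneous of degree $d$. Separating even and odd parts gives $\Gamma_d(x)x=0$ on all of $\R^3$.

The coefficient tensor of $\Gamma_1$ is symmetric in one pair of indices and skew in another, so it vanishes. The biquadratic form $p\cdot\Gamma_2(x)p$ is unchanged by $p\mapsto p+tx$. For the action of $\mathrm{SL}_2$ on pairs $(x,p)$, it is thus a highest weight vector of weight zero, and hence an invariant. So it is a quadratic form in $J=x\times p$. After a rotation,
\[
E=\tfrac12(c_1J_1^2+c_2J_2^2+c_3J_3^2),\qquad c_j>0 .
\]

The vector $J$ evolves by Euler's equations. If $c_1<c_2<c_3$, the linearization at a nonzero point of the second axis has a positive eigenvalue. Since $J$ is a submersion off the zero-section, the differential of $\Phi_t$ would grow exponentially, contrary to Lemma \ref{poly} with $\epsilon=0$. So two of the $c_j$ agree, and $E$ is a multiple of $|J|^2+aJ_3^2$ with $a>-1$. That is, $g$ is a multiple of $g_a$, and we may assume $g=g_a$.

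Consider the meridian $r=\sigma$, starting at a pole with initial covector $z$. Put $q=1+a\sin^2\sigma$. The normal Jacobi fields with initial data $(y,\dot y)=(1,0)$ and $(0,1)$ are
\begin{equation}\label{jacobi}
y_1=\frac{\cos\sigma-a\sigma\sin\sigma}{\sqrt q},\qquad y_2=\frac{\sin\sigma}{\sqrt q}.
\end{equation}
Indeed, $y_2$ comes from the rotations, and $(y_1/y_2)'=-1/y_2^2$. The space $P_z(-\sigma)$ consists of the initial data of Jacobi fields vanishing at time $\sigma$, so it contains $(1,a\sigma-\cot\sigma)$. It is negative for $\sigma\in\HH$, which means that $\im(a\sigma-\cot\sigma)>0$. Taking $\sigma=i\tau$ with $\tau\to\infty$ gives $a\ge0$.
\end{proof}

\section{Magnetic fields on surfaces}\label{sec:mag}

Let $(M,g,\beta)$ be an entire oriented surface with curvature $K$, and let $\beta$ be $B$ times the area form. We compare the flows for $\epsilon\beta$ with the geodesic flow.

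\begin{lemma}\label{variation}
Along a unit-speed geodesic $\gamma$ of $g$, define $w$ and $I$ by
\[
\ddot w+Kw=0,\quad w(0)=1,\quad\dot w(0)=-i,\qquad I(\sigma)=\int_0^\sigma B(\gamma(t))\,w(t)\,dt .
\]
Then the germs at $0$ of $I/w^2$ and $I^2/w^2$ continue holomorphically to $\HH$, and $|I^2/w^2|\le C|\sigma|^\nu$ for $\im\sigma\ge1$.
\end{lemma}

\begin{proof}
Let $0<\epsilon\le1$, and consider the orbit of the field $\epsilon\beta$ with the same initial covector $z$ as $\gamma$. Let $\mathbf t$ be its unit tangent, and let $(\mathbf n,\mathbf t)$ be an oriented orthonormal frame. Then $\nabla_t\mathbf t=\kappa\mathbf n$, with $\kappa=\epsilon B$. For a variation $x\mathbf t+y\mathbf n$ of the orbit, let $\delta$ be the variation of the speed, which is constant in time. The linearized equations are
\[
\dot x=\delta+\kappa y,\qquad\ddot y+K_\epsilon y=-\kappa\delta,\qquad K_\epsilon=K+\kappa^2-\epsilon\,dB(\mathbf n).
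\]
In the coordinates $(x,y;\delta,\dot y)$, the form $\omega^{\epsilon\beta}$ is $dx\wedge d\delta+dy\wedge d\dot y$, and the vertical space is $x=y=0$.

Define $w_\epsilon$ as we defined $w$, with $K_\epsilon$ in place of $K$, and let $I_\epsilon=\int_0^\sigma\kappa w_\epsilon\,dt$. Consider the solutions with initial data
\[
e_0=(0,0;1,0),\qquad e_1=(1,0;0,0),\qquad e_2=(0,1;0,-i).
\]
Their positions $(x,y)$ will be written $(x_0,y_0)$, $(1,0)$ and $(I_\epsilon,w_\epsilon)$. The span of $e_1$ and $e_2$ is a semipositive Lagrangian subspace. It is transverse to $P^{\epsilon\beta}_z(-\sigma)$ for real $\sigma$, because $w_\epsilon$ has no real zeros. It is also transverse for $0<\im\sigma\le1/\epsilon$, where $P^{\epsilon\beta}_z(-\sigma)$ is negative by Lemma \ref{strip}. So there are unique holomorphic functions $m_1$ and $m_2$ on this closed strip with
\[
e_0-m_1e_1-m_2e_2\in P^{\epsilon\beta}_z(-\sigma).
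\]
Evaluating the Hermitian form on this vector gives $\im m_1\ge|m_2|^2$.

For real $\sigma$ we have $y_0=m_2w_\epsilon$ and $x_0=m_1+m_2I_\epsilon$. Since $(w_\epsilon\dot y_0-\dot w_\epsilon y_0)^{\cdot}=-\kappa w_\epsilon$, we obtain
\begin{equation}\label{m}
m_2'=-I_\epsilon/w_\epsilon^2,\qquad m_1'=1+I_\epsilon^2/w_\epsilon^2,\qquad m_1(0)=m_2(0)=0 .
\end{equation}
For real $t$ with $|t|\le1/\epsilon$, Lemma \ref{poly} bounds $w_\epsilon$ and $\dot w_\epsilon$ by $C(1+|t|)^\nu$. The same bound holds for $1/w_\epsilon$, because $\im(\bar w_\epsilon\dot w_\epsilon)=-1$. Hence, for some $\nu\ge2$, we have
\begin{equation}\label{mbound}
\Big|\frac1{m_1+i}-\frac1{\sigma+i}\Big|\le C\epsilon^2|\sigma+i|^\nu,\qquad
\Big|\frac{m_2}{m_1+i}\Big|\le C\epsilon|\sigma+i|^\nu
\end{equation}
on the interval $[-1/\epsilon,1/\epsilon]$. Both left sides are at most $2$ throughout the strip. So (\ref{mbound}) also holds on the upper half of the circle $|\sigma|=1/\epsilon$. By the maximum principle it holds on the upper half-disk, with $C$ independent of $\epsilon$.

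Thus on each compact subset of $\HH$, for $\epsilon$ small, the functions $\epsilon^{-2}(m_1-\sigma)$ and $\epsilon^{-1}m_2$ are bounded by $2C|\sigma+i|^{\nu+2}$. Near $\sigma=0$, by (\ref{m}), they converge to primitives of $I^2/w^2$ and $-I/w^2$. Vitali's theorem and Cauchy's estimate complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
Sufficiency was shown in Section \ref{sec:exist}. For necessity, we pass to the orientation cover. By Lemma \ref{zero}, $(M,g)$ has an entire Grauert tube, so $K\ge0$ by \cite{LS}. By the Gauss--Bonnet theorem and Theorem \ref{sphere}, $M$ is a flat torus or, after rescaling, $(S^2,g_a)$ with $a\ge0$.

On the torus, apply Lemma \ref{variation} to a closed geodesic, and put $q=1$ and $\tilde w=1-i\sigma$. On the sphere, apply it to a meridian, and put
\[
q=1+a\sin^2\sigma,\qquad\tilde w=-(a\sigma+i-\cot\sigma)\sin\sigma .
\]
In both cases $w=\tilde w/\sqrt q$, by (\ref{jacobi}) in the second. The function $\tilde w$ has no zeros in $\HH$, and all zeros of $q$ are simple. The function $b=B(\gamma(\sigma))/\sqrt q$ is real analytic and periodic on $\R$, and $I'=b\tilde w$.

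By the lemma, $Iq$ and $I^2q$ are holomorphic on $\HH$. The first fact makes $I$ meromorphic. The second excludes poles, since the zeros of $q$ are simple. So $b=I'/\tilde w$ is holomorphic on $\HH$, and by reflection it is entire and periodic.

For large $\im\sigma$, the lemma gives $|I|\le C|\sigma|^\nu|\tilde w|\,|q|^{-1/2}$, and $|\tilde w|$ and $|q|$ vary by bounded factors on disks of radius $1$. By Cauchy's estimate,
\[
|b(\sigma)|\le C|\sigma|^\nu|q(\sigma)|^{-1/2}.
\]
A periodic entire function of polynomial growth is constant, so $b$ is constant. If $a>0$, then $|q|$ grows exponentially with $\im\sigma$, so $b=0$. Since the meridians cover $S^2$, we get $\beta=0$ in this case.

On the round sphere, $B$ is constant on each meridian, and so equals its value at the pole. On the torus, $B$ is constant on each closed geodesic, and using two lattice directions shows that $B$ is constant. In both cases $\beta$ is parallel.
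\end{proof}

\end{document}
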